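\documentclass[letterpaper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ol}{\overline}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
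\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Prime values of $f(a,b)$ with $b$ in a general thin set, $f$ quadratic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an irreducible primitive binary quadratic form. We count primes $f(a,b)$ with $b$ confined to a set of integers of size $Y$, assuming only that few pairs from the set have a large common factor. We obtain an asymptotic formula if the set has $Y^{1/2-o(1)}$ elements, and the right order of magnitude if it has $Y^{2/5+\ep}$ elements. Apart from their error terms, the theorems of Friedlander and Iwaniec, Heath-Brown and Li, and Xiao on primes $f(a,b^2)$ and $f(a,p^2)$ are special cases. Moreover $f(a,p^2)$ still represents infinitely many primes when $p$ is restricted to any set of primes of exponent greater than $4/5$.
\end{abstract}

\maketitle

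\section{Introduction}

Few thin sequences are known to contain infinitely many primes, and many of the known ones arise by restricting one variable of a binary quadratic form. Fouvry and Iwaniec \cite{FouI} counted the primes $a^2+b^2$ with $b$ in any set whose density is at least a negative power of the logarithm. Friedlander and Iwaniec \cite{FI1} were able to take $b$ to be a square, and Heath-Brown and Li \cite{HBL} the square of a prime. Lam, Schindler and Xiao \cite{LSX} carried the first of these results over to positive definite forms. Xiao \cite{Xiao} then treated every irreducible primitive form
\[f(x,y)=f_2x^2+f_1xy+f_0y^2\in\bZ[x,y],\]
and proved asymptotic formulae for the number of primes $f(a,b^2)$ and $f(a,p^2)$ up to $X$, with relative error $O(\log\log X/\log X)$.

Say that a set of integers of size about $Y$ has \emph{exponent} $\kappa$ if it has $Y^{\kappa+o(1)}$ elements. The squares have exponent $1/2$, and the proofs in \cite{FI1,HBL,Xiao} depend on their special structure. For the nearby sequence $a^2+(b^2+1)^2$, Merikoski \cite{Mer1} found the order of magnitude of the number of primes. He also considered $a^2+b^2$ with $b$ in a general set \cite{Mer2}, and obtained an asymptotic formula for exponents greater than $4/5$, provided that the set is not concentrated on the multiples of a large integer. Without this proviso he obtained a lower bound for exponents close to $1$.

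We show that Xiao's theorems remain true when the squares are replaced by a general set of exponent $1/2$, and that primes can be found down to exponent $2/5$. Let $\rho_\ell(p)$ be the number of $x \pmod p$ with $p\mid f(x,\ell)$, and put
\[\fS(\ell)=\prod_p\Big(1-\frac{\rho_\ell(p)}p\Big)\Big(1-\frac1p\Big)^{-1},\qquad
M_\ell(X)=\fS(\ell)\int_{2\le f(x,\ell)\le X}\frac{dx}{\log f(x,\ell)}.\]
Thus $M_\ell(X)$ is the Hardy--Littlewood prediction for
\[\pi_\ell(X)=\#\{x\in\bZ: f(x,\ell)\text{ is a prime not exceeding }X\}.\]
Throughout we write $Y=X^{1/2}$ and $L=\exp((\log X)^{1/20})$. Our main result is the following.

\begin{theorem}\label{MT}
Let $f$ be irreducible and primitive. Fix $c,\ep,A>0$ and $0\le\delta\le1/20$. Let $\cS\subseteq[Y/L,cY]$ be a set of integers such that
\begin{equation}\label{hyp}
|\cS|\ge X^{1/4-\delta+\ep}\quad\text{and}\quad\#\{(\ell_1,\ell_2)\in\cS^2:\gcd(\ell_1,\ell_2)>L\}\le|\cS|^2L^{-\ep}.
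\end{equation}
Then for $\ell\in\cS$ we have
\begin{equation}\label{main}
(1-340\delta^2)M_\ell(X)-E_\ell\le\pi_\ell(X)\le(1+1500\delta^2)M_\ell(X)+E_\ell,
\end{equation}
where $E_\ell\ge0$ and $\sum_{\ell\in\cS}E_\ell\ll Y|\cS|(\log X)^{-A}$.
\end{theorem}

For $\delta=0$ this is an asymptotic formula, saving any power of $\log X$, for sets of exponent greater than $1/2$. For $\delta=1/20$ it gives the right order of magnitude for exponents greater than $2/5$. Nothing is assumed about the distribution of $\cS$ in the reduced residue classes to any modulus. Letting $\delta$ tend to $0$ gives an asymptotic formula at exponent $1/2$, of which the following is an instance.

\begin{theorem}\label{MT2}
Let $f$ be irreducible and primitive, let $G\in\bZ[y]$ be a quadratic polynomial with leading coefficient $G_2$, and fix $c>0$. Let $\mathfrak A$ be the area of the region $0<f(x,G_2y^2)\le1$, $0<y\le c$. Then
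\[\sum_{1\le b\le cX^{1/4}}\pi_{G(b)}(X)=(\nu\mathfrak A+o(1))\frac{X^{3/4}}{\log X},\qquad
\sum_{p\le cX^{1/4}}\pi_{G(p)}(X)=(4\nu^*\mathfrak A+o(1))\frac{X^{3/4}}{(\log X)^2}.\]
Here $\nu$ is the product over $p$ of the mean of $(p-\rho_{G(b)}(p))/(p-1)$ over $b\pmod p$, and $\nu^*$ is the same product with the mean taken over $b\not\equiv0\pmod p$.
\end{theorem}

The case $G(y)=y^2$ gives Theorems 1.1 and 1.2 of \cite{Xiao}, with the constants in Bateman--Horn form and with a weaker error term. The second condition in \eqref{hyp} holds for any large set of pairwise coprime integers. Applying Theorem \ref{MT} to the set of exceptions therefore gives:

\begin{theorem}\label{MT3}
Let $f,c,\ep,A,\delta$ be as in Theorem \ref{MT}, and let $k\in\{1,2\}$. Then \eqref{main} holds with $\ell=p^k$ and $E_\ell=Y(\log X)^{-A}$ for all but $O(X^{1/4-\delta+\ep})$ of the primes $p$ with $cY<p^k\le2cY$.
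\end{theorem}

\begin{corollary}\label{cor}
Suppose also that $f$ is not negative definite and that $f(x,1)\not\equiv x(x+1)\pmod2$. Let $k\in\{1,2\}$, and let $\mathcal P$ be any set of primes having at least $Z^{2k/5+\ep}$ elements up to $Z$ for arbitrarily large $Z$. Then there are infinitely many primes $f(a,p^k)$ with $p\in\mathcal P$.
\end{corollary}

One would like an asymptotic formula for every set of exponent greater than $1/3$, with no condition on common factors. We do not prove this. Our bilinear estimate needs one variable to be smaller than $|\cS|^2$, which causes the terms in $\delta^2$. A set consisting of multiples of one large integer would require information on Hecke $L$-functions of large conductor, as explained in \cite{Mer2}.

\subsection{Sketch of the proof of Theorem \ref{MT}}
As in \cite{FouI,FI1}, the bilinear sums take the form $\sum\alpha(w)\beta(z)\lambda_{\det(w,z)}$, with $w,z\in\bZ^2$ and $\lambda$ supported on $\cS$. The Cauchy--Schwarz inequality leads to the distribution of the ratios $\ell_2/\ell_1$ modulo $\det(z_1,z_2)$. Earlier papers evaluate this distribution. We use only an upper bound for its second moment, which holds for any set.

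To get a saving from that bound, we force $\det(z_1,z_2)$ to be divisible by a chosen integer $m$, and let $m$ run over many divisors of one integer $W$. If the bilinear sum is large, the terms belonging to different $m$ must be correlated. This means that $\beta(z)$ resembles $\beta(hz)$ for many rational matrices $h$, up to Dirichlet characters. We call such a $\beta$ \emph{coherent}. The property no longer involves $\cS$.

If the characters are principal, a coherent function must be biased to a small modulus, and the prime number theorem excludes this. For non-principal characters there are other examples, modelled on the Jacobi--Kubota symbol of \cite{FI1}. We do not classify them, but show directly that our coefficients, being convolutions, are not among them.

The comparison of two sequences and the splitting of $\beta$ in Section \ref{prelim} are due to Heath-Brown \cite{HB1}. The sieve is Harman's \cite{Har}, with weights in the style of Ford and Maynard \cite{FM}. Sections \ref{algebra} and \ref{typeI} follow \cite{FouI,LSX,Xiao}. The use of many divisors is similar in spirit to Tao's entropy decrement argument \cite{Tao}, and taking powers of an operator, as in Lemma \ref{power}, is a familiar device; see for instance \cite{HR}. We use the recent theorem that there are no Siegel zeros \cite{OAI,Gra} at one point, in Section \ref{chars}.

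\subsection{Organization of the paper}
Section \ref{sieve} deduces the theorems from a Type I and a Type II estimate. Section \ref{algebra} describes the factorizations of $f(x,\ell)$, and Section \ref{typeI} proves the Type I estimate. Section \ref{prelim} reduces the Type II estimate to three propositions, which are proved in Sections \ref{principal}, \ref{inverse} and \ref{chars}.

\subsection*{Notation}
The discriminant of $f$ is $\Delta_f$, and $K=\bQ(\sqrt{\Delta_f})$. We assume that $\ep\le1/100$ and that $X$ is large, and put $B=|\cS|$ and
\begin{gather*}
\theta=\tfrac14+\delta,\qquad\eta=10^{-5}\ep,\qquad J=4\lfloor(\log X)^{1/10}\rfloor,\qquad R=(\log X)^J,\qquad P=X^{\eta/J},\\
Z_0=\exp((\log X)^{3/5}),\qquad Z_1=\lceil X^{1/1000}\rceil,\qquad Z_2=X^{1/10}.
\end{gather*}
Thus $B\ge X^{1/2-\theta+\ep}$. Each of $\log X,L,2^J,R,Z_0,P,Z_1$ exceeds every fixed power of the one before it. We write $U\lesssim V$ for $|U|\le R^{O(1)}V$, and $U\approx V$ for $U\lesssim V\lesssim U$. The letter $C$ denotes a constant that is large in terms of the exponents already implied. The least and greatest prime factors of $n$ are $P^-(n)$ and $P^+(n)$, and $n$ is \emph{rough} if $P^-(n)\ge Z_0$. Rectangles have sides parallel to the axes.

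\section{The comparison sieve}\label{sieve}

We have $(2f_2x+f_1\ell)^2=\Delta_f\ell^2+4f_2f(x,\ell)$. Hence for any set $E\subseteq\bR$ of measure $H$,
\begin{equation}\label{meas}
\operatorname{meas}\{x:f(x,\ell)\in E\}\ll H^{1/2}.
\end{equation}
Let $I_\ell$ be the interval of those $t\in(X/L^2,X]$ with $\Delta_f\ell^2+4f_2t>X/L^2$. The density of the values of $f(x,\ell)$ on this interval is
\[\iota_\ell(t)=2(\Delta_f\ell^2+4f_2t)^{-1/2}\one_{I_\ell}(t),\]
a function of total variation $O(L/Y)$. Let $\rho(d)$ be the number of roots of $f(x,1)$ modulo $d$. Let $\varrho$ be completely multiplicative, with $\varrho(p)=\rho(p)$ for $p\ge Z_0$ and $\varrho(p)=0$ otherwise. For squarefree rough $n$, it counts the ideals of $K$ of norm $n$. We compare the sequences
\[a_\ell(n)=\#\{x:\gcd(x,\ell)=1,\ f(x,\ell)=n\},\qquad b_\ell(n)=\fS(\ell)\iota_\ell(n)\varrho(n),\]
both taken to be $0$ unless $n$ is rough and lies in $I_\ell$. Note that $\fS(\ell)\ll\log X$. By \eqref{meas} and the prime ideal theorem,
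\begin{equation}\label{ab}
\sum_pa_\ell(p)=\pi_\ell(X)+O(Y/L),\qquad\sum_pb_\ell(p)=M_\ell(X)+O(YL^{-1/2}).
\end{equation}

For coefficients $|\lambda_\ell|\le1$ supported on $\cS$, put $c_n=\sum_\ell\lambda_\ell(a_\ell(n)-b_\ell(n))$. A quantity is \emph{negligible} if it is $O_A(YB(\log X)^{-A})$ for every $A$, uniformly in $\lambda$.

\begin{proposition}\label{propI}
For every fixed $C$,
\[\sum_{d\le X^{1-\theta+\ep/2}}\max_t\Big|\sum_{n\le t,\ d\mid n}c_n\Big|\ll YBR^{-C}.\]
\end{proposition}

\begin{proposition}\label{propII}
Let $X^{\theta-\ep/4}\le N\ll X^{1-2\theta}$, let $\alpha$ be bounded, and let $\beta(n)$ be one of the following:
\begin{enumerate}
\item[(i)] the number of representations $n=p_1\cdots p_r$, with each $p_i$ in a given subinterval of $[Z_1,X]$;
\item[(ii)] $e(\vartheta\min(P^-(n),Z_1))$ for rough $n$ and $0$ otherwise, where $\vartheta\in\bR$.
\end{enumerate}
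Then $\sum_m\sum_{N<n\le2N}\alpha(m)\beta(n)c_{mn}$ is negligible.
\end{proposition}

We assume these for the rest of the section. Integers divisible by $p^2$ with $p\ge Z_1$ may be ignored. This is clear for $b_\ell$. For $a_\ell$, the primes $p\le X^{1/3}$ account for $O(Y/Z_1+X^{1/3})$ values of $x$. For each $k\le X^{1/3}$ the equation $f(x,\ell)=kp^2$ has $X^{o(1)}$ solutions, since each gives a representation of $\Delta_f\ell^2$ by the form $u^2-4f_2kv^2$.

Call $n$ \emph{good} if it has a divisor in $[X^\theta/L^2,X^{1-2\theta}]$, and \emph{bad} otherwise. An integer in $(X/L^2,X]$ with a divisor in $[X^{2\theta},X^{1-\theta}]$ is good. For $n=p_1\cdots p_r$ with $Z_1\le p_1<\dots<p_r$, put $t_i=\log p_i/\log X$. A function of such $n$ is \emph{polytopal} if, for each $r$, it is a bounded combination of $O(1)$ indicator functions of convex polytopes in the $t_i$.

\begin{lemma}\label{poly}
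If $F$ is polytopal then $\sum_{n\ \mathrm{good}}F(n)c_n$ is negligible.
\end{lemma}

\begin{proof}
It suffices to treat one polytope on which a fixed subproduct lies in $[X^\theta/L^2,X^{1-2\theta}]$. Cover it by cubes of side $(\log X)^{-C}$. The sum of $c_n$ over a whole cube is negligible, by Proposition \ref{propII}(i). Since $a_\ell,b_\ell\ge0$, the cubes meeting the boundary therefore contribute at most twice the sum of $\sum_\ell b_\ell(n)$ over them, plus a negligible amount. They contain $O(X(\log X)^{r-C})$ tuples with product at most $X$, so by \eqref{meas} this is $O(YB(\log X)^{O(1)-C/2})$.
\end{proof}

\begin{lemma}\label{fund}
Let $Z\in\{Z_1,Z_2\}$, and let $\xi$ be bounded and supported on $d\le X^{2\theta}$. Then $\sum_{P^-(n)\ge Z}c_n\sum_{d\mid n}\xi(d)$ is negligible.
\end{lemma}

\begin{proof}
Write $n=dk$ with $P^-(d)\ge Z$. Let $e$ run over the divisors of $k$ composed of primes less than $Z$. In the sum $\sum_e\mu(e)$, read the primes of $e$ in decreasing order and stop when $de$ first exceeds $X^{2\theta}$. This gives
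\[\one_{P^-(k)\ge Z}=\sum_{de\le X^{2\theta}}\mu(e)+\sum_{X^{2\theta}<de\le X^{2\theta}P^-(e)}\mu(e)\one_{P^-(k/e)\ge P^-(e)}.\]
The product $de$ determines $d$ and $e$, and in the last sum $de\le X^{1-\theta}$ because $\theta\le3/10$.

For $Z=Z_1$, apply Proposition \ref{propI} to the first sum. In the second, write the condition as $\min(P^-(k/e),Z_1)-P^-(e)\ge0$ and detect it by a Fourier integral, at a cost $O(\log X)$. Proposition \ref{propII}(ii) then applies. For $Z=Z_2$, use the identity for those $k$ with $P^-(k)\ge Z_1$. The first sum is covered by the case just proved, and the second by Lemma \ref{poly}.
\end{proof}

Now put
\[\Xi(n)=\sum_{d\mid n,\ d<X^\theta}\mu(d)+\frac12\sum_{d\mid n,\ X^{1-2\theta}<d<X^{2\theta}}\mu(d).\]
Let $T_2(n)$ count the divisors $pp'>X^{1-2\theta}$ of $n$ with $p<p'<X^\theta$. Let $T_3(n)$ count the divisors $pp'p''>X^{1-2\theta}$ with $p<p'<p''$ and $p'p''<X^\theta$. Let $T_1(n)=T_2(n)$ if $n$ has exactly three prime factors, and $T_1(n)=0$ otherwise.

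\begin{lemma}\label{comb}
If $n\in(X/L^2,X]$ is bad and squarefree and $P^-(n)\ge Z_2$, then
\[0\le\one_{n\ \mathrm{prime}}-\Xi(n)+T_3(n)\le T_1(n)+4T_3(n).\]
\end{lemma}

\begin{proof}
Let $F$ be the first sum in $\Xi$. The divisors occurring in neither sum are the complements of those in the first, so $\Xi=\frac12(1-\mu(n))F$. We may thus assume that $r$ is odd, and the case $r=1$ is clear. We have $F=1-s_1+s_2$, where $s_i$ counts the divisors less than $X^\theta$ with $i$ prime factors. If $r=3$ then $s_1\in\{1,2\}$ and $F=-T_1$.

Let $r\ge5$. No subsum of the $t_i$ lies in $[\theta,1-2\theta]$, an interval containing $[3/10,2/5]$. As $t_1+t_2\le2/5$, we have $t_1+t_2<\theta$. If $t_1+t_3>2/5$ then $t_3>1/4$ and $\sum t_i\ge2t_1+3t_3>1$. So $t_1+t_3<\theta$, whence $t_3<1/5$ and $t_2+t_3<\theta$. Any three of the $t_i$ have sum at least $3/10$, and so greater than $1-2\theta$. Therefore $r\le7$, $s_2\ge3$ and $T_3\ge1$, which gives $F\ge-3T_3$. Finally, a pair counted by $s_2$ either contains $p_1$, or forms with $p_1$ a triple counted by $T_3$. Hence $F\le T_3$.
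\end{proof}

\begin{proof}[Proof of Theorem \ref{MT}]
All sums are over $n$ with $P^-(n)\ge Z_2$. By Lemmas \ref{poly} and \ref{fund}, $\sum_pc_p$ differs negligibly from the sum over bad $n$ of $c_n$ times the middle term of Lemma \ref{comb}. Lemma \ref{fund} also applies to $T_2\ge T_1$. Since $\lambda$ is arbitrary, we obtain
\[-\sum_n(T_1+4T_3)(n)b_\ell(n)\le\sum_p(a_\ell(p)-b_\ell(p))\le\sum_n(T_2+4T_3)(n)b_\ell(n),\]
up to errors whose absolute values have a negligible sum over $\ell$.

The region in $(t_1,t_2)$ defining $T_2$ has area $4\delta^2$. On it $t_1t_2\ge0.03$ and $t_1t_2(1-t_1-t_2)\ge0.018$. The region defining $T_3$ has volume $\max(7\theta-2,0)^3/72\le\delta^2/180$, and on it $t_1t_2t_3\ge0.002$. These lower bounds need only be checked at the vertices for $\theta=3/10$. Buchstab's function is at most $1$, so the cofactors with no prime factor below $Z_2$ have $\varrho$-density at most $(10+o(1))/\log X$. The prime ideal theorem now bounds $\sum_nT_i(n)b_\ell(n)$ by $223\delta^2M_\ell$, $1334\delta^2M_\ell$ and $28\delta^2M_\ell$ for $i=1,2,3$ respectively. The theorem follows from \eqref{ab}.
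\end{proof}

\begin{proof}[Proof of Theorem \ref{MT2}]
Put $Z=cX^{1/4}$. Let $\cS$ consist of the numbers $|G(b)|$, where $b$ runs over the integers, or the primes, in $(Z(\log X)^{-3},Z]$. Smaller $b$ are estimated trivially. For $d\ll Z^2$ there are $O(Zd^{-1/3})$ integers $b\le Z$ with $d\mid G(b)$. So the number of pairs in \eqref{hyp} is
\[\ll ZL^{-1/3}\sum_{\ell\in\cS}\tau(\ell)\ll Z^2L^{-1/4}.\]
Theorem \ref{MT} therefore applies for every small $\delta>0$, with $\ep=\delta/2$.

The factor of $\fS(\ell)$ at $p$ depends only on whether $p\mid\ell$, and its two values differ by $O(1/p)$. Truncating the product in the usual way, we find that $\fS(G(b))$ has mean $\nu$ over the integers and $\nu^*$ over the primes. The result follows by partial summation, the factor $4$ coming from $\log X/\log Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
There are arbitrarily large $H$ for which $H<p^k\le2H$ holds for at least $H^{2/5+\ep/3}$ primes $p\in\mathcal P$. Take $Y=H/c$ with $c$ small in terms of $f$. Then $M_{p^k}(X)\gg Y/\log X$ for these primes, and we apply Theorem \ref{MT3} with $\delta=1/20$ and with $\ep/10$ in place of $\ep$.
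\end{proof}

\section{The multiplicative structure in terms of ideals}\label{algebra}

Put $\varpi=(f_1+\sqrt{\Delta_f})/2$ and $\cO=\bZ[\varpi]$. Since $f$ is primitive, $\ff=f_2\bZ+\varpi\bZ$ is an invertible ideal of $\cO$. Its norm is $|f_2|$, and $\Nm(f_2x+\varpi\ell)=f_2f(x,\ell)$. Ideals of rough norm are prime to the conductor, so they factor uniquely.

Suppose that $\gcd(x,\ell)=1$ and that $f(x,\ell)=mn$ is rough. The ideal $(f_2x+\varpi\ell)\ff^{-1}$ has norm $mn$ and no rational prime divisor. It therefore has exactly one divisor of norm $n$. Write this divisor as $z\fc^{-1}$, where $\fc$ lies in a fixed set of representatives of $\operatorname{Pic}(\cO)$ and $z\in\fc$ lies in a fixed fundamental domain for the units. Then
\begin{equation}\label{decomp}
f_2x+\varpi\ell=wz,\qquad w\in\ff\fc^{-1}\subseteq\fc^{-1},
\end{equation}
and $w,z$ are primitive vectors of the lattices $\fc^{-1},\fc$. Conversely, each such pair $w,z$ determines $x$ and $\ell$.

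The fundamental domain is a finite union of sectors $\cF$. On each of them $\Nm z$ has constant sign, and both conjugates of $z$ have size $\asymp|\Nm z|^{1/2}$. If $n\asymp N$, $mn\ll X$ and $\ell\ll Y$, it follows that $|z|\asymp N^{1/2}$ and $|w|\ll(X/N)^{1/2}$.

In \eqref{decomp} we have $\ell=\operatorname{Tr}(wz/\sqrt{\Delta_f})$. The trace dual of $\cO$ is $\cO/\sqrt{\Delta_f}$, so this is a perfect pairing of $\fc^{-1}$ with $\fc$. We identify both lattices with $\bZ^2$ in such a way that
\begin{equation}\label{det}
\ell=\det(w,z).
\end{equation}
For an arithmetic function $\beta$, we write $\beta_\fc(z)=\beta(\Nm(z\fc^{-1}))$ when $z\in\fc$ is primitive, and $\beta_\fc(z)=0$ otherwise.

\section{Type I estimates}\label{typeI}

We use the large sieve for roots of quadratic congruences \cite[Proposition 3]{BBDT}:
\begin{equation}\label{roots}
\sum_{D<d\le2D}\ \sum_{f(\nu,1)\equiv0\ (d)}\Big|\sum_{k\le H}\gamma_ke\Big(\frac{\nu k}d\Big)\Big|^2\ll(D+H)\sum_k|\gamma_k|^2.
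\end{equation}
In proving Proposition \ref{propI} we may assume that $\lambda_\ell\ge0$. We may also assume that $\fS(\ell)\ne0$, since otherwise $a_\ell=b_\ell=0$. In particular $\gcd(\ell,f_2)=1$. Put
\begin{align*}
A_d(t)&=\sum_\ell\lambda_\ell\,\#\{x:\gcd(x,\ell)=1,\ f(x,\ell)\in I_\ell\cap(0,t],\ d\mid f(x,\ell)\},\\
A_d^*(t)&=\frac{\rho(d)}d\sum_{\gcd(\ell,d)=1}\lambda_\ell\frac{\varphi(\ell)}\ell\int_0^t\iota_\ell(u)\,du.
\end{align*}

\begin{lemma}\label{level}
For some $\ep'>0$ we have $\sum_{d\le YBX^{-\ep/4}}\max_t|A_d(t)-A_d^*(t)|\ll YBX^{-\ep'}$.
\end{lemma}

\begin{proof}
Both functions increase with $t$. By \eqref{meas}, $A_d^*$ changes by $O(\rho(d)YB/(dH^{1/2}))$ when $t$ changes by $X/H$. Taking $H$ to be a small power of $X$, we see that a power saving for each fixed $t$ is enough.

If $\gcd(x,\ell)=1$, then $d\mid f(x,\ell)$ exactly when $x\equiv\nu\ell\pmod d$ for a root $\nu$, and this root is unique. Remove the coprimality by M\"obius inversion, writing $x=ex'$ and $\ell=e\ell'$. The congruence becomes $x'\equiv\nu\ell'$ modulo $d'=d/\gcd(d,e)$. Let $E$ be a small power of $X$. By the divisor bound, the terms with $e>E$ contribute $O(YBX^{o(1)}/E)$ in total. At the same cost we may smooth the range of $x$ on the scale $Y/E$.

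Apply Poisson summation in $x'$. The zero frequency gives $A_d^*(t)$, with the same error, because $\sum_{e\mid\ell}\mu(e)\gcd(d,e)/e=\one_{\gcd(d,\ell)=1}\varphi(\ell)/\ell$. For $d'\asymp D$, only the frequencies $0<|h|\le H=E^3D/Y$ remain. Split $h$ into dyadic ranges and separate the variables in the Fourier transform by Mellin inversion, at a cost $E^{O(1)}$. Cauchy--Schwarz and \eqref{roots}, with $k=|h|\ell'$, bound these terms by
\[E^{O(1)}\frac YD\,D^{1/2}(D+HY)^{1/2}(HB)^{1/2}\ll E^{O(1)}(YBD)^{1/2}.\]
This is a power saving when $E$ is small enough.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propI}]
Only rough $d$ contribute. Detect the roughness of $n$ by upper and lower bound sieves of level $X^{\ep/4}$. Lemma \ref{level} and the fundamental lemma \cite[Corollary 6.10]{FI3} show that, up to an admissible total error, the contribution of $a_\ell$ for a given $d$ is
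\begin{equation}\label{mainI}
\frac{\varrho(d)}d\sum_\ell\lambda_\ell\prod_{p<Z_0}\Big(1-\frac{\rho_\ell(p)}p\Big)\int_0^t\iota_\ell(u)\,du.
\end{equation}
Here prime factors $p\ge Z_0$ of $\ell$ and square factors of $d$ have been ignored, at a cost $O(YB(\log X)^{O(1)}/Z_0)$.

Put $V=\prod_{p<Z_0}(1-1/p)$. By the prime ideal theorem, the product in \eqref{mainI} is $V\fS(\ell)(1+O(R^{-C}))$ for every $C$. The fundamental lemma applied to the ideals of $K$ gives likewise $\sum_{k\le u}\varrho(k)=Vu(1+O(R^{-C}))$ for $u\ge X^{1/5}$. By partial summation, $b_\ell$ also contributes \eqref{mainI}.
\end{proof}

\section{Type II estimates: preliminary steps}\label{prelim}

From now on, the functions $\alpha,\beta,\phi$ on $\bZ^2$ are supported on primitive vectors. We often use the fact that a lattice of covolume $d$ has $O(1+r^2/d)$ primitive vectors of length at most $r$.

Call $d$ \emph{admissible} if it is squarefree and rough and has $O(J)$ prime factors. A non-zero integer of size $X^{O(1)}$ has $\lesssim1$ admissible divisors. There are at most $2d$ sublattices of $\bZ^2$ of admissible index $d$, and each primitive vector lies in exactly one. Two primitive vectors $z,z'$ lie in the same one when $d\mid\det(z,z')$, that is, when $z'\equiv az\pmod d$ for a unit $a$.

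A \emph{family at scale $D$} is a set of admissible $d\approx D$, with a Dirichlet character $\chi_d$ modulo each $d$. It is \emph{principal} if every $\chi_d$ is principal. It is \emph{twisted} if the conductor of every $\chi_d$ has a prime factor greater than $P$. On the primitive vectors of each lattice $\Lambda$ of index $d$, fix a function $t_\Lambda$ of modulus $1$ such that
\[t_\Lambda(z')=\chi_d(a)t_\Lambda(z)\quad\text{whenever }z'\equiv az\pmod d.\]
It is unique up to a constant factor. Let $\cG$ be the set of integer matrices $g$ with $|\det g|$ in the family and $\|g\|\lesssim D^{1/2}$. Each lattice equals $g\bZ^2$ for $\lesssim1$ of them, so $|\cG|\lesssim D^2$. Put
\[\beta^g(x)=\beta(gx)\,t_{g\bZ^2}(gx).\]

Let $D\le N^{9/10}$ and $N\le X$, with $D$ at least a fixed positive power of $X$. A function $\beta\lesssim1$ is \emph{coherent at $(N,D)$} for the family if there is a function $\phi\lesssim1$, supported on $|x|\lesssim(N/D)^{1/2}$, such that
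\begin{equation}\label{coh}
\sum_{g\in\cG}|\langle\beta^g,\phi\rangle|\gtrsim DN.
\end{equation}
The left side is always $\lesssim DN$. A function $\beta\lesssim1$ supported on $|z|\lesssim N^{1/2}$ is \emph{$C$-uniform} if its sum over any residue class, to any modulus, within any rectangle is at most $NR^{-C}$ in absolute value.

\begin{remark}\label{soft}
A primitive vector lies in $g\bZ^2$ for $\lesssim D$ matrices $g\in\cG$. So \eqref{coh} survives a change in $\beta$ of $\ell^1$-norm at most $NR^{-C}$. If a linear combination with coefficients of total size $\lesssim1$ is coherent, then so is one of its terms.

If $\cR$ is bounded by $O(1)$ arcs of lines and conics, and $\beta\one_\cR$ is coherent, then $\beta$ is coherent. To see this, divide $\cG$ into cubes of side $R^{-C}D^{1/2}$, and let $g^*$ be the centre of the cube containing $g$. Then $\one_\cR(gx)=\one_\cR(g^*x)$ unless $gx$ is one of $R^{O(1)-C}N$ points near the boundary. Select one cube and absorb $\one_\cR(g^*x)$ into $\phi$.
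\end{remark}

\begin{proposition}\label{propA}
If $D\le N^{1/20}$, and $C$ is large in terms of the implied exponents, then a $C$-uniform function is not coherent at $(N,D)$ for any principal family.
\end{proposition}

\begin{proposition}\label{propB}
Let $N$ be as in Proposition \ref{propII}. Let $\alpha,\beta$ be bounded and supported on $|w|\ll(X/N)^{1/2}$ and $|z|\ll N^{1/2}$. If
\[\Sigma=\sum_{w,z}\alpha(w)\beta(z)\lambda_{\det(w,z)}\]
satisfies $|\Sigma|\ge YBL^{-\eta}$, then $\beta$ is coherent at $(N,X^{\eta/4})$ for a family that is principal or twisted.
\end{proposition}

Now let $\beta$ be as in Proposition \ref{propII}, restricted to $(N,2N]$. Divide this range into $\lceil R^{C_0}\rceil$ equal intervals $I$. On each $I$, let $\beta^\sharp$ be the constant multiple of the indicator function of the rough numbers for which $\beta^\flat=\beta-\beta^\sharp$ satisfies $\sum_{n\in I}\beta^\flat(n)\varrho(n)=0$. Both parts are bounded, and
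\begin{equation}\label{flat}
\sum_{n\le t}\beta^\flat(n)\varrho(n)\ll NR^{-C_0}\quad\text{for all }t.
\end{equation}

\begin{proposition}\label{propC}
The function $\beta^\flat_\fc\one_\cF$ is $C$-uniform if $C_0\ge3C+3$. It is not coherent at $(N,X^{\eta/4})$ for any twisted family.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{propII}]
Proposition \ref{propI} disposes of $\beta^\sharp$. By \eqref{flat} and partial summation, $\beta^\flat$ makes a negligible contribution against $b_\ell$. It remains to bound $\sum\lambda_\ell\alpha(m)\beta^\flat(n)a_\ell(mn)$.

Divide the ranges of $n$ and $\ell$ into $(\log X)^C$ intervals each. Replace the condition $mn\in I_\ell$ by $mn_0\in I_{\ell_0}$, where $n_0,\ell_0$ are the left endpoints. By \eqref{meas} this affects $O(Y(\log X)^{-C/2})$ values of $x$ for each $\ell$. The error is acceptable by Cauchy--Schwarz and the standard bound
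\[\sum_{x\ll Y,\ \gcd(x,\ell)=1}\tau(f(x,\ell))^2\ll Y(\log X)^{O(1)}.\]

Next insert \eqref{decomp} and \eqref{det}, and drop the condition $\gcd(x,\ell)=1$. This adds only values of $x$ that share a prime $p\ge Z_0$ with $\ell$. There are $O(Y\log X/Z_0)$ of these, each with $\exp(O((\log X)^{2/5}))$ factorizations, so their contribution is negligible.

We are left with $O((\log X)^{2C})$ sums $\Sigma$, in which the second coefficient is $\beta^\flat_\fc\one_\cF$ restricted to an interval of norms. The exponents implied in Proposition \ref{propB} do not depend on $C_0$. If $C_0$ is large enough, Remark \ref{soft} and the three propositions show that each sum is at most $YBL^{-\eta}$.
\end{proof}

\section{Proof of Proposition \ref{propA}}\label{principal}

The three lemmas of this section will also be used later. In the first two, $\beta\lesssim1$ is supported on $|z|\lesssim N^{1/2}$ and the family is arbitrary.

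Let $\cH$ be the set of rational matrices $h$ with $\|h\|,\|h^{-1}\|\lesssim1$ such that $|\det h|=d'/d$ and $dh$ is integral, for some coprime $d,d'$ in the family. The lattice $\Lambda_h=\{z\in\bZ^2:hz\in\bZ^2\}$ has index $d$, and $h\Lambda_h$ has index $d'$. Put
\[\mathcal C(h)=\sum_{z\in\Lambda_h}\beta(z)t_{\Lambda_h}(z)\,\ol{\beta(hz)t_{h\Lambda_h}(hz)},\]
so that $\mathcal C(h)\lesssim N/D$. We note that
\begin{equation}\label{counth}
\text{given $\Lambda_h$ and $d'$, there are $\lesssim D$ choices for $h$.}
\end{equation}
Indeed, let $e_1,e_2$ be a reduced basis of $\Lambda_h$. Then $|he_i|\lesssim|e_i|$, and once $y=he_1$ is chosen, $he_2$ lies on one of two lines parallel to $y$. The number of choices is $\lesssim\sum_y(1+\gcd(y)|e_2|/|y|)\lesssim|e_1||e_2|$.

\begin{lemma}\label{equiv}
Coherence at $(N,D)$ is equivalent to each of
\[\mathrm{(a)}\quad\sum_{g,g'\in\cG}|\langle\beta^g,\beta^{g'}\rangle|\gtrsim D^3N,\qquad\mathrm{(b)}\quad\sum_{h\in\cH}|\mathcal C(h)|\gtrsim D^3N.\]
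When it holds, one may take $\phi=D^{-2}\sum_g\omega_g\beta^g$ with $|\omega_g|\le1$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, \eqref{coh} gives $\|\sum_g\omega_g\beta^g\|_2^2\gtrsim D^3N$ for suitable $\omega_g$. This implies (a) and the last claim. Conversely, (a) gives \eqref{coh} with $\phi=\beta^{g'}$ for some $g'$.

In (a), only $\lesssim D^4/Z_0$ pairs have determinants with a common factor. For the others the inner product is $\mathcal C(g'g^{-1})$, and each $h$ arises $\lesssim1$ times. So (a) implies (b).

At most $R^{O(1)-2C}D^2$ lattices of index $\lesssim D$ have a non-zero vector shorter than $R^{-C}D^{1/2}$. Call these \emph{skew}. By \eqref{counth} we may discard from (b) those $h$ with $\Lambda_h$ skew. For the others, take $g$ to be a reduced basis of $\Lambda_h$ and $g'=hg$. This gives (a).
\end{proof}

\begin{lemma}\label{power}
Let $n$ be a bounded even integer with $D^n\le N^{9/10}$. If $\beta$ is coherent at $(N,D)$ for a principal or twisted family, then it is coherent at $(N,D^n)$ for a family of the same kind.
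\end{lemma}

\begin{proof}
On square-summable functions of primitive vectors, define
\[\mathcal T_hF(z)=\ol{t_{\Lambda_h}(z)}\,t_{h\Lambda_h}(hz)F(hz)\]
if $hz$ is a primitive integer vector, and $\mathcal T_hF(z)=0$ otherwise. The adjoint is $\mathcal T_{h^{-1}}$. By (b) there is a self-adjoint $\mathcal T=\sum_h\omega_h\mathcal T_h$, with $|\omega_h|\le1$, such that $\langle\mathcal T\beta,\beta\rangle\gtrsim D^3N$. Jensen's inequality gives $\langle\mathcal T^n\beta,\beta\rangle\gtrsim D^{3n}N$.

Expand this as a sum over $h_1,\dots,h_n$, with moduli $d_i,d_i'$. By \eqref{counth}, each tuple of moduli contributes $\lesssim D^nN$. So we may discard the $\lesssim D^{2n}/Z_0$ tuples that are not pairwise coprime.

For the remaining tuples put $H_i=h_i\cdots h_1$ and $H=H_n$. At each prime $p$, one of $H_i$ and $HH_i^{-1}$ lies in $\mathrm{GL}_2(\bZ_p)$. Hence every $H_iz$ is a primitive integer vector as soon as $z$ and $Hz$ are. For the same reason, $H$ and the moduli determine the lattices $H_i^{-1}\bZ^2$, and so they determine the $h_i$ up to $\lesssim1$ choices. Moreover $H_{i-1}$ is invertible modulo $d_i$, and $HH_i^{-1}$ is invertible modulo $d_i'$. It follows that $\mathcal T_{h_1}\cdots\mathcal T_{h_n}$ is a constant of modulus $1$ times $\mathcal T_H$, formed with the characters $\prod\chi_{d_i}$ and $\prod\chi_{d_i'}$.

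Each product $d_1\cdots d_n$ has $\lesssim1$ such factorizations. Choosing one at random for each product, independently, we find a family at scale $D^n$ for which (b) holds.
\end{proof}

\begin{lemma}\label{BDH}
Let $F\lesssim1$ be any function on $\bZ^2$ supported on $|z|\lesssim N^{1/2}$, and let $Q\le N^{1/4}$. Write $F(q,s)$ for its sum over $z\equiv s\pmod q$. Then
\begin{equation}\label{bdh1}
\sum_{q\le Q\ \mathrm{rough}}\ \sum_{s\ (q)}|F(q,s)-q^{-2}F(1,0)|\lesssim QNZ_0^{-1/2}.
\end{equation}
If $F$ is $C$-uniform, then
\begin{equation}\label{bdh2}
\sum_{q\le Q}\ \sum_{s\ (q)}|F(q,s)|\le QNR^{O(1)-C/8}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma(k)$ be the sum of $|\widehat F|^2$ over the points of exact order $k$ in $(\bR/\bZ)^2$. By Cauchy--Schwarz and Parseval, the square of the inner sum in \eqref{bdh2} is at most $\sum_{k\mid q}\sigma(k)$. The same holds for \eqref{bdh1}, with $k=1$ omitted. The two-dimensional large sieve \cite{Hux} gives $\sum_{k\le Q}\sigma(k)\lesssim(Q^4+N)N$. So the divisors $k\ge E$ contribute $\lesssim QN^2/E$ to the sum of these squares. Taking $E=Z_0$ proves \eqref{bdh1}. For \eqref{bdh2} take $E=R^{C/4}$, and use $\sigma(k)\le k^6N^2R^{-2C}$ for $k<E$.
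\end{proof}

\begin{proof}[Proof of Proposition \ref{propA}]
Suppose that $\beta$ is coherent. By Lemma \ref{power} we may assume that $Q=N/D$ lies in $[N^{1/10},N^{1/5}]$. Apply Cauchy--Schwarz to (a), and then let $g,g'$ range over all integer matrices in a cube of side $\approx D^{1/2}$. This gives
\[\sum_{x,x'}\Big|\sum_g\beta(gx)\ol{\beta(gx')}\Big|^2\gtrsim Q^2D^4,\]
where $x,x'$ are primitive and of length $\lesssim Q^{1/2}$. The inner sum is $\lesssim D^2$, and each value of $q=|\det(x,x')|$ occurs for $\lesssim Q$ pairs. So we may restrict to $q\approx Q$.

We have $x\equiv ax'\pmod q$ for a unit $a$. Fix $z'=gx'$. Each row of $g$ then runs over consecutive integer points of a line. Hence $gx$ runs over the points of the class $az'\pmod q$ in some rectangle. It follows that
\[\sum_{q\approx Q}\ \sum_{s\ (q)}\max_\cR\Big|\sum_{z\in\cR,\ z\equiv s\ (q)}\beta(z)\Big|\gtrsim QN.\]
Round the rectangles to a sufficiently fine grid of mesh $\approx N^{1/2}$. By the pigeonhole principle, the same bound then holds for one fixed rectangle. This contradicts \eqref{bdh2}.
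\end{proof}

\section{Proof of Proposition \ref{propB}}\label{inverse}

\begin{lemma}\label{bases}
A planar lattice of covolume $\Delta$ has $O(V/\Delta)$ bases in a parallelogram of area $V$ centred at the origin.
\end{lemma}

\begin{proof}
After a linear map we may work in a disc of radius $r\asymp V^{1/2}$. The first vector has length $t\in[\Delta/r,r]$, and has $O(r/t)$ partners. Now sum $(1+t^2/\Delta)r/t$ over dyadic values of $t$.
\end{proof}

\subsection{Cauchy--Schwarz with a prescribed divisor}
Divide the primes in $(P,2P]$ into $2J$ sets of nearly equal size. Choose one prime uniformly from each, independently, and label these $p_{i,0},p_{i,1}$ for $1\le i\le J$. Let $W\le X^{3\eta}$ be their product, and for $\sigma\in\{0,1\}^J$ put $m_\sigma=\prod_ip_{i,\sigma_i}$. A given subproduct takes any value $d$ with probability $\lesssim1/d$.

Each $\ell$ occurs in $O(Y)$ terms of $\Sigma$. So deleting those $\ell$ that are not coprime to $W$ changes $\Sigma$ by $\lesssim YB/P$ on average. Call the new sum $\Sigma_W$. Let $\Phi\ge0$ be a fixed compactly supported Lipschitz function such that $\Phi_0(w)=\Phi(w(N/X)^{1/2})\ge1$ on the support of $\alpha$. For $m=m_\sigma$, apply Cauchy--Schwarz in $w$ and in the lattice of index $m$ containing $z$:
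\begin{equation}\label{CS}
|\Sigma_W|^2\ll\frac XN\,m\sum_{m\mid\det(z_1,z_2)}\beta(z_1)\ol{\beta(z_2)}\sum_{w\ \mathrm{primitive}}\Phi_0(w)\lambda_{\ell_1}\ol{\lambda_{\ell_2}},\qquad\ell_i=\det(w,z_i).
\end{equation}

Suppose that $\Delta=|\det(z_1,z_2)|=mq$ is not zero. Write $z_2=az_1+\Delta z'$, where $z_1,z'$ is a basis of $\bZ^2$ and $a$ is a unit modulo $\Delta$. Then
\[\pm w=\frac{\ell_2z_1-\ell_1z_2}\Delta=\frac{\ell_2-a\ell_1}\Delta z_1-\ell_1z'.\]
So $w$ is a primitive integer vector exactly when
\begin{equation}\label{cong}
\ell_2\equiv a\ell_1\pmod{mq}\quad\text{and}\quad\gcd(\ell_1,(\ell_2-a\ell_1)/q)=1.
\end{equation}
The second condition depends only on $a\pmod q$. If $k=\gcd(\ell_1,\ell_2)$, then \eqref{cong} forces $k\mid q$ and allows at most $k$ values of $a$.

The rows of the matrix $(z_1\ z_2)$ form a basis of the lattice $\{(s,t):t\equiv as\pmod\Delta\}$. By Lemma \ref{bases}, there are $O(N/\Delta)$ pairs $z_1,z_2$ with given $\Delta$ and $a$. Hence each pair $\ell_1,\ell_2$ accounts for $O(N\log X/m)$ terms with $\Delta\ne0$.

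Each of the following classes of terms has at most $NB^2L^{-3\eta}/m$ members, and we discard them all.
\begin{enumerate}
\item Those with $\Delta=0$. There are $O(YB)$ of these, and $NB\ge YX^{\ep/2}$.
\item Those with $k>L$. Here we use \eqref{hyp}.
\item Those with $\gcd(q,W)>1$ or $\Omega(q)>10\log L$. The sum of $1/q$ over such $q$ is $O(L^{-3})$, by Rankin's trick with the weight $(3/2)^{\Omega(q)}$.
\item Any subset of those with $\Delta\le2N/L^2$. The support of $\Phi_0$ confines the rows above to a parallelogram of area $O(\Delta Y/\ell_1)=O(\Delta L)$. So each pair $\ell_1,\ell_2$ accounts for $O(N/(mL))$ such terms.
\end{enumerate}

Divide the ranges of the $z_i$ into squares of side $N^{1/2}L^{-10}$, and those of the $\ell_i$ into intervals of length $YL^{-10}$. By (4), we keep only the pairs of squares on which $|\det|>N/L^2$ throughout. On each of the $O(L^{60})$ resulting boxes, $\Phi_0(w)$ varies by $O(L^{-6})$, and may be replaced by a constant independent of $\sigma$.

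Fix a box, and let $\beta_1,\beta_2$ be the restrictions of $\beta$ to the two squares. Put
\[S_\Delta(a)=\sum_{|\det(z_1,z_2)|=\Delta,\ z_2\equiv az_1\ (\Delta)}\beta_1(z_1)\ol{\beta_2(z_2)},\]
so that $S_\Delta(a)\ll L^2$. For a unit $b\pmod m$, define a vector $T(m,b)$, indexed by the pairs $(q,a)$ with $a\in(\bZ/q\bZ)^\times$, as follows. If $\gcd(q,m)=1$, its entry is $mS_{mq}$ evaluated at the class that is $a\pmod q$ and $b\pmod m$. Otherwise its entry is $0$. Only $q\ll N/m$ occur, so
\begin{equation}\label{Tnorm}
\|T(m,b)\|_2^2\ll L^4N^2.
\end{equation}

For a unit $b\pmod W$, let $\nu(b)$ be the number of remaining pairs $\ell_1,\ell_2$ with $\ell_2\equiv b\ell_1\pmod W$. Let $K_b(q,a)$ be the sum of $\lambda_{\ell_1}\ol{\lambda_{\ell_2}}$ over those pairs which also satisfy the conditions \eqref{cong} on $a\pmod q$. Set $K_b(q,a)=0$ unless $q\ll N$ and $q$ survives (3). Averaging \eqref{CS} over $\sigma$, we see that the hypothesis $|\Sigma|\ge YBL^{-\eta}$ gives, for some box,
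\begin{equation}\label{large}
\bE_W\Big|\sum_{b\ (W)}\sum_{q,a}K_b(q,a)\,\bE_\sigma T(m_\sigma,b)(q,a)\Big|\ge L^{-61}NB^2.
\end{equation}

\subsection{Comparing the divisors}
If two pairs $(\ell_1,\ell_2)$ and $(\ell_3,\ell_4)$ both contribute to $K_b(q,a)$, then $q\mid\ell_1\ell_4-\ell_2\ell_3$, and there are at most $L$ choices for $a$. If $\ell_1\ell_4\ne\ell_2\ell_3$, then (3) leaves $(\log X)^{O(\log L)}=2^{o(J)}$ choices for $q$. By (2), each pair has the same ratio as at most $L$ pairs. Hence
\[\sum_{\nu(b)>0}\frac{\|K_b\|_2^2}{\nu(b)}\le2^{o(J)}\sum_b(\nu(b)+N)\le2^{o(J)}(B^2+WN)\le2^{o(J)}B^2.\]
The last step is where we need $N\ll X^{1-2\theta}$. By Cauchy--Schwarz, \eqref{large} now gives
\[\bE_W\sum_b\nu(b)\,\bE_{\sigma,\sigma'}\langle T(m_\sigma,b),T(m_{\sigma'},b)\rangle\ge2^{-o(J)}N^2B^2.\]

By Hoeffding's inequality, $\sigma$ and $\sigma'$ differ in fewer than $J/4$ places with probability at most $e^{-J/8}$. In view of \eqref{Tnorm}, we may therefore fix $\sigma,\sigma'$ differing in at least $J/4$ places. Since $W$ is admissible,
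\[\bE_W\,W\sum_b\nu(b)^2\le\sum_{\ell_1,\dots,\ell_4}\bE_W\,W\one_{W\mid\ell_1\ell_4-\ell_2\ell_3}\lesssim B^4+X^{3\eta}B^2\lesssim B^4,\]
where the pairs are still subject to (2). A further application of Cauchy--Schwarz removes $\nu$. With $b$ now uniformly distributed, we have
\begin{equation}\label{corr}
\bE\,|\langle T(m_\sigma,b),T(m_{\sigma'},b)\rangle|\gtrsim N^2.
\end{equation}
The set $\cS$ plays no further part.

Write $m_\sigma=de$, where $d$ is the product of the primes in $J/4$ of the places where $\sigma,\sigma'$ differ. Then $d\approx D=X^{\eta/4}$. The pair $(d,b\bmod d)$ is independent of everything else in \eqref{corr}. Let $(d',b'\bmod d')$ be an independent copy of it, and put $b'\equiv b\pmod e$. Cauchy--Schwarz eliminates $T(m_{\sigma'},b)$ and gives
\begin{equation}\label{Gamma}
\bE\,|\Gamma_e|\gtrsim N^2,\qquad\Gamma_e=\langle T(de,b),T(d'e,b')\rangle.
\end{equation}
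We may assume that $\gcd(d,d')=1$, as this fails with probability $\lesssim1/P$.

\subsection{Extracting the characters}
The inner product $\Gamma_e$ is a sum over pairs $z_1,z_2$ and $z_1',z_2'$ with determinants $\pm deq$ and $\pm d'eq$, the sign being fixed by the box. The two pairs have the same value of $a$ modulo $eq$. Write $z_2=az_1+eqy$ and $z_2'=az_1'+eqy'$. The matrix $h$ taking $z_1,y$ to $z_1',y'$ takes $z_i$ to $z_i'$. It has determinant $d'/d$ and norm $\lesssim1$, and $dh$ is integral. So $h\in\cH$.

Conversely, let such an $h$ be given, and let $z_1,z_2\in\Lambda_h$ be primitive with primitive images. Completing $z_1$ to a basis of $\Lambda_h$ shows that $z_1,z_2$ and $hz_1,hz_2$ have the same value of $a$ modulo $\det(z_1,z_2)/d$. We may drop the condition $\gcd(q,dd'e)=1$. Indeed, for given $h$ and $z_1$ it excludes $\lesssim N/(deP)$ vectors $z_2$, which changes $\Gamma_e$ by $\lesssim N^2/P$ on average over $b,b'$.

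The primitive vectors of $\Lambda_h$ occupy $\varphi(d)$ classes $r\pmod d$. Those of $h\Lambda_h$ occupy $\varphi(d')$ classes $r'\pmod{d'}$. Let $G_i(r,r',s)$ be the sum of $\beta_i(z)\ol{\beta_i(hz)}$ over
\[z\equiv r\pmod d,\qquad hz\equiv r'\pmod{d'},\qquad z\equiv s\pmod e,\]
and let $G_i(r,r')$ be the sum without the last condition. The first two conditions define $d'$ classes modulo $dd'$, so $G_i(r,r',s)\lesssim N/(D^3e^2)$. Up to the error just noted,
\[\Gamma_e=dd'e^2\sum_h\sum_{r,r',s}G_1(r,r',s)\ol{G_2(br,b'r',bs)}.\]
By \eqref{counth} there are $\lesssim D^2$ matrices $h$ here. Apply \eqref{bdh1} within each class modulo $dd'$, averaging over $e$. This lets us replace $G_i(r,r',s)$ by $e^{-2}G_i(r,r')$, with a mean error $\lesssim N^2Z_0^{-1/2}$ in $\Gamma_e$. Thus \eqref{Gamma} holds with $\Gamma_e$ replaced by
\[\Gamma^*=dd'\sum_h\sum_{r,r'}G_1(r,r')\ol{G_2(br,b'r')}=\sum_{\chi\ (d)}\sum_{\chi'\ (d')}\chi(b)\ol{\chi'(b')}\,\Theta(\chi,\chi'),\]
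where
\[\Theta(\chi,\chi')=\frac{dd'}{\varphi(dd')}\sum_h\mathcal C_1(h)\ol{\mathcal C_2(h)},\]
and $\mathcal C_i(h)$ is formed from $\beta_i$ and the characters $\chi,\chi'$.

By Parseval, $\sum_{\chi,\chi'}|\mathcal C_i(h)|^2\lesssim(N/D)^2$, so $\sum|\Theta|\lesssim N^2$. On the other hand $\bE\sum|\Theta|^2=\bE|\Gamma^*|^2\gtrsim N^4$. So with probability $\gtrsim1$ over $d,d'$, there are characters with $|\Theta(\chi,\chi')|\gtrsim N^2$.

It remains to make $\chi$ independent of $d'$. The formula above with $e=1$ shows that $\Theta(\chi,\chi')$ differs by $\lesssim N^2/P$ from $\langle T_\chi,T_{\chi'}\rangle$, where $T_\chi=\bE_b\ol{\chi(b)}T(d,b)$. Thus the characters found satisfy $\|T_\chi\|_2,\|T_{\chi'}\|_2\gtrsim N$. By \eqref{Tnorm} and Parseval, each modulus has only $\lesssim1$ such characters. Choose one at random for each modulus, independently. For some choice we have $\bE|\Theta(\chi_d,\chi_{d'})|\gtrsim N^2$, and therefore $\sum_{h\in\cH}|\mathcal C_1(h)|\gtrsim D^3N$.

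By Lemma \ref{equiv} and Remark \ref{soft}, $\beta$ is coherent. Finally, split the sum \eqref{coh} according as $\chi_d$ is principal or not. All prime factors of $d$ exceed $P$, so the larger part belongs to a principal or a twisted family. \qed

\section{Character sums}\label{chars}

In this section we prove Proposition \ref{propC}.

\subsection{Uniformity}
We use Mitsui's prime number theorem in the form of the main theorem of Kai \cite{Kai}. There are $c_K,c_K'>0$ with the following property. Let $\fa$ be a fractional ideal of $K$, let $\Nm\fq\le\exp(c_K'\sqrt{\log x})$, and let $\mathcal K\subset K\otimes\bR$ be convex and lie within $(x\Nm\fa)^{1/2}$ of the origin. Consider the $\pi\in\mathcal K$ in a given class generating $\fa/\fq\fa$ for which $\pi\fa^{-1}$ is prime. If there is no Siegel zero, then
\begin{equation}\label{mitsui}
\sum_\pi\log\Nm(\pi\fa^{-1})=\frac{c_K\operatorname{vol}(\mathcal K)}{\Nm\fa\,\varphi_K(\fq)}+O_K\big(x\exp(-c_K'\sqrt{\log x})\big).
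\end{equation}
A Siegel zero of a real Hecke character would be a zero of the zeta function of a field of degree at most $4$. By Stark \cite[Lemma 8]{Sta}, it would then be a zero of the zeta function of a quadratic subfield. This is now known to be impossible: $L(s,(d/\cdot))$ has no real zero greater than $1-c_0/\log|d|$, for an absolute constant $c_0>0$ (see \cite{OAI} and \cite[Corollary 2]{Gra}). So \eqref{mitsui} holds unconditionally.

In proving $C$-uniformity we may assume that the modulus $q$ is at most $R^C$. Let $\cF'\subseteq\cF$ be a sector and let $I$ be an interval. We claim that, for every fixed $C'$,
\begin{equation}\label{cell}
\sum_{\substack{z\in\cF',\ z\equiv s\ (q)\\ \Nm(z\fc^{-1})\in I}}\beta^\flat_\fc(z)=\varkappa\sum_{n\in I}\beta^\flat(n)\varrho(n)+O(NR^{-C'}),
\end{equation}
where $\varkappa\ll1$ depends only on $\fc,\cF',q,s$. Norms that are not squarefree contribute $\lesssim N/Z_0$. For the others, write $z\fc^{-1}=\fk\mathfrak p$ with $\Nm\mathfrak p>P^+(\Nm\fk)$. For fixed $\fk$, the coefficient is a step function of $\Nm\mathfrak p\ge Z_0$ with $\lesssim1$ steps. Apply \eqref{mitsui} with $\fa=\fk\fc\cO_K$ and $\fq=(q\Delta_f)$, use partial summation, and sum over $\fk$. This proves \eqref{cell}, because $\exp(c_K'\sqrt{\log Z_0})$ exceeds every power of $R$.

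By \eqref{flat}, the left side of \eqref{cell} is $O(NR^{-C_0})$. Divide $\cF$ and $(N,2N]$ into $\lceil R^{C+1}\rceil$ equal parts each. The resulting cells that meet the boundary of a given rectangle contain $O(NR^{-C-1})$ points. The other cells contribute $O(NR^{2C+2-C_0})$. This proves the first assertion of Proposition \ref{propC}.

\subsection{Twisted families}
Call an arithmetic function $\beta$ \emph{twisted at $(N,D)$} if $\beta_\fc$ is coherent at $(N,D)$ for a twisted family and some invertible ideal $\fc$. Only finitely many ideals $\fc$ will occur.

\begin{lemma}\label{smooth}
The indicator function of the rough numbers is not twisted at $(N,D)$.
\end{lemma}

\begin{proof}
Replace it by an upper bound sieve of level $E=\exp((\log X)^{4/5})$. By the fundamental lemma, the $\ell^1$ error on $|z|\lesssim N^{1/2}$ is $O(NR^{-C})$ for every $C$. Fix a sieve modulus $e\le E$ and the class of $g$ modulo $e$. The divisibility condition can then be absorbed into $\phi$, and \eqref{coh} would give
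\[\sum_{g\in\cG}\Big|\sum_x\chi_d(r_g\cdot x)\ol{\phi(x)}\Big|\gtrsim DNE^{-5}.\]
Here $d=|\det g|$, and $r_g\in\mathbb P^1(\bZ/d\bZ)$ spans the rows of $g$ modulo $d$. Each point occurs for $\lesssim1$ matrices.

Let $p>P$ divide the conductor of $\chi_d$. The sum of $\chi_d(r\cdot x)\ol{\chi_d(r\cdot x')}$ over $r\in\mathbb P^1(\bZ/d\bZ)$ vanishes unless $p\mid\det(x,x')$, which happens for $\lesssim(N/D)^2/P$ pairs. By Cauchy--Schwarz, the left side above is $\lesssim DNP^{-1/2}$. This is a contradiction, as $E=P^{o(1)}$.
\end{proof}

\begin{lemma}\label{conv}
Let $\gamma\lesssim1$ be supported on admissible numbers of size $\asymp U$, and let $\kappa\lesssim1$ be supported on rough numbers of size $\asymp V$, where $UV\asymp N$.
\begin{enumerate}
\item[(i)] If $U^{5/9}\le D\le V^{9/10}$ and $\gamma*\kappa$ is twisted at $(N,D)$, then $\kappa$ is twisted at $(V,D)$.
\item[(ii)] If $N^{1/10}\le D\le N^{1/5}$, and $U\le N^{1/50}$ is at least a fixed positive power of $X$, then $\gamma*\kappa$ is not twisted at $(N,D)$.
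\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $(\gamma*\kappa)_\fc$ is coherent. As in Section \ref{algebra}, the convolution is a sum over divisors $\fu$ of $z\fc^{-1}$ of norm $m\asymp U$. We may fix the class of $\fu$. Write $\fu=u\fc_1^{-1}$ with $u$ in the fundamental domain, and $z=uv$ with $v\in\fc_2=\fc\fc_1^{-1}$. Multiplication by $u$ is an integer matrix from $\fc_2$ to $\fc$, of determinant $\pm m$ and norm $\asymp U^{1/2}$. Let $\kappa$ now denote $\kappa_{\fc_2}$, restricted to a sufficiently large disc of radius $\lesssim V^{1/2}$. Then the function
\[\beta(z)=\sum_{uv=z}\gamma(m)\kappa(v)\qquad(z\text{ primitive})\]
is coherent. Take $\phi$ as in the last claim of Lemma \ref{equiv}, and put $Q=V/D$.

In \eqref{coh}, we may assume that $d=|\det g|$ is coprime to $m$, at a cost $\lesssim DN/Z_0$. The $v$ with $uv\in g\bZ^2$ then form a lattice $\Lambda_0$ of index $d$, and for fixed $u$ the map $g\bZ^2\mapsto\Lambda_0$ is a bijection. So we may also discard the skew $\Lambda_0$. Let $g_0$ be a reduced basis of $\Lambda_0$, and put $k=g^{-1}ug_0$. This is an integer matrix with $|\det k|=m$ and $\|k\|\lesssim U^{1/2}$.

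For $v=g_0y$, the vector $uv=gky$ is primitive exactly when $g_0y$ and $ky$ both are. Moreover $t_{g\bZ^2}(uv)$ is a constant multiple of $t_{\Lambda_0}(v)$. Hence \eqref{coh} and Cauchy--Schwarz give
\begin{equation}\label{triple}
\sum_{(u,g_0,k)}\Big|\sum_y\kappa^{g_0}(y)\ol{\phi(ky)}\Big|^2\gtrsim UD^2Q^2.
\end{equation}
We let the outer sum run over all triples of the stated sizes with $g_0\in\cG$, $|\det k|=m$, $\gcd(\det g_0,m)=1$ and $ug_0k^{-1}$ integral. Given $u$ and $g_0$, the lattice $k^{-1}\bZ^2$ is determined, so there are $\lesssim1$ choices for $k$. Expand the square in \eqref{triple} as a sum over $y,y'$ of length $\lesssim Q^{1/2}$.

\smallskip
(i) Apply Cauchy--Schwarz in $y,y',u,k$, which together take $\lesssim Q^2U^2$ values. This gives
\[\sum_{g_0,g_0'}n(g_0,g_0')\,|\langle\kappa^{g_0},\kappa^{g_0'}\rangle|^2\gtrsim D^4Q^2,\]
where $n(g_0,g_0')$ counts the pairs $(u,k)$ that form a triple with both $g_0$ and $g_0'$.

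Let $v_1,v_2\in\fc_2$ be the columns of $g_0$, and $v_1',v_2'$ those of $g_0'$. Given such a pair $(u,k)$, choose a primitive $y$ with $ky\equiv0\pmod m$. Then $ug_0y\in m\fc$. As $\fu\ol\fu=(m)$, this says that $y_1v_1+y_2v_2\in\ol\fu\fc_2$, and the same holds for $g_0'$. Hence
\[v_1v_2'-v_2v_1'\in\ol\fu\fc_2^2.\]
If the left side is not zero, then $n(g_0,g_0')\lesssim1$, because $m$ is admissible. By the divisor bound, it is zero for at most $D^2X^{o(1)}$ pairs, and for these $n(g_0,g_0')\lesssim U\le D^{9/5}$. These pairs can be discarded, and we obtain condition (a) of Lemma \ref{equiv} for $\kappa$.

\smallskip
(ii) For given $y,y'$ and any integer matrix $g_0$ invertible modulo $m$, put
\[F_u(g_0)=\sum_{k:\ ug_0k^{-1}\ \mathrm{integral}}\ol{\phi(ky)}\phi(ky'),\]
and put $F_u(g_0)=0$ for other $g_0$. This function is $\lesssim1$ and is periodic modulo $m$. Apply Cauchy--Schwarz to \eqref{triple} in $y,y',g_0$, and extend $g_0$ to a cube of side $\approx D^{1/2}$:
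\[\sum_{y,y'}\bE_{g_0}\Big|\sum_uF_u(g_0)\Big|^2\gtrsim Q^2U^2.\]

If $m$ and $m'$ are coprime, the average of $F_u\ol{F_{u'}}$ differs by $\lesssim U^2D^{-1/2}$ from the product of the means over complete periods. There are $\lesssim U^2/Z_0$ other pairs $u,u'$. So we may replace each $F_u$ by its mean. Integrality of $ug_0k^{-1}$ is one non-trivial linear condition on $g_0$ modulo each prime dividing $m$. Thus each $k$ occurs in the mean with a weight in $[0,1/m]$. Summing over $y,y'$ first, we find that
\[\sum_{k,k'}\Big|\sum_y\phi(ky)\ol{\phi(k'y)}\Big|^2\gtrsim U^4Q^2.\]
By Lemma \ref{equiv}, $\phi$ is coherent at $(N/D,U)$ for a principal family.

By Proposition \ref{propA}, the sum of $\phi$ over some class modulo $q$ in some rectangle is $\gtrsim N/D$. Necessarily $q\lesssim1$, so $q$ is coprime to every $d$. Now recall that $\phi=D^{-2}\sum_g\omega_g\beta^g$. Restrict $g$ to a class modulo $q$ and to a small cube, as in Remark \ref{soft}. The conditions on $x$ then become conditions on $z=gx$ that do not depend on $g$. Thus some restriction $F$ of $\beta$ satisfies
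\[\sum_d\ \sum_{[\bZ^2:\Lambda]=d}\Big|\sum_{z\in\Lambda}F(z)t_\Lambda(z)\Big|\gtrsim DN.\]
The primitive vectors of different lattices $\Lambda$ occupy disjoint sets of classes modulo $d$. Since $\chi_d$ is not principal, $t_\Lambda$ has sum $0$ over its classes. So the last display contradicts \eqref{bdh1}.
\end{proof}

\begin{proof}[Proof of the second assertion of Proposition \ref{propC}]
We use Remark \ref{soft} throughout. In particular, we may ignore norms that are not squarefree. By Lemma \ref{smooth} we may ignore $\beta^\sharp$. It suffices to show that $\beta$ is not twisted at $(N,X^{\eta/4})$.

Suppose first that $\beta$ is of type (ii), and let $n_1$ be the part of $n$ composed of primes less than $Z_1$. If $n_1>Z_1$, multiply the primes of $n$ in increasing order until their product $k$ first exceeds $Z_1$. Then $k\le Z_1^2$ and $\beta(n)=\beta(k)$. Separate the condition $P^-(n/k)>P^+(k)$ by a Fourier integral. This expresses the part of $\beta$ with $n_1>Z_1$ in terms of convolutions having a factor of length between $Z_1$ and $Z_1^2\le N^{1/100}$.

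The rest of $\beta$, and any $\beta$ of type (i), is a bounded combination of functions $\gamma*\pi_1*\dots*\pi_r$. Here $r=O(1)$, $\gamma$ is bounded and supported on rough numbers up to $Z_1$, and each $\pi_i$ is the indicator function of the primes in a subinterval of $[Z_1,2N]$. To each $\pi_i$ apply Heath-Brown's identity \cite{HB0}, restricted to rough numbers. It says that on $[1,2N]$ the von Mangoldt function is
\[\sum_{j=1}^{100}(-1)^{j-1}\binom{100}j\,\mu_0^{*j}*1^{*(j-1)}*\log,\]
where $\mu_0$ is the restriction of $\mu$ to $[1,(2N)^{1/100}]$. Divide all variables into intervals of relative length $R^{-C}$. This removes the logarithms and the conditions on products, with an $\ell^1$ error at most $NR^{O(1)-C/2}$.

So if $\beta$ is twisted, then so is a convolution $\gamma_1*\dots*\gamma_s$ with $s=O(1)$. Each $\gamma_i$ is bounded and supported on rough numbers of size $\asymp U_i$, and $\prod U_i\asymp N$. Moreover one of the following holds.
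\begin{enumerate}
\item[(A)] Some $U_i$ lies between a fixed positive power of $X$ and $N^{1/50}$.
\item[(B)] The largest length $U_s$ exceeds $N^{1/50}$, and $\gamma_s$ is the indicator function of the rough numbers in an interval.
\end{enumerate}
Rankin's trick with the weight $J^{\omega(n)}$ shows that the integers with more than $CJ$ prime factors carry $\ell^1$ mass at most $NR^{O(1)-C/10}$. We may therefore restrict each $\gamma_i$ to admissible numbers, except that in case (B) we leave $\gamma_s$ as it is.

In case (A), use Lemma \ref{power} to raise the scale to some $D\in[N^{1/10},N^{1/5}]$. This contradicts Lemma \ref{conv}(ii). In case (B), raise the scale to some $D\in[U_s^{3/5},U_s^{7/10}]$, and apply Lemma \ref{conv}(i) to remove $\gamma_1,\dots,\gamma_{s-1}$ in turn. Then $\gamma_s$ is twisted at $(U_s,D)$, contrary to Lemma \ref{smooth}.
\end{proof}

This proves Proposition \ref{propC}, and with it Proposition \ref{propII} and Theorem \ref{MT}.

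\begin{thebibliography}{99}

\bibitem{BBDT} A.~Balog, V.~Blomer, C.~Dartyge and G.~Tenenbaum, \emph{Friable values of binary forms}, Comment. Math. Helv. \textbf{87} (2012), 639--667.

\bibitem{FM} K.~Ford and J.~Maynard, \emph{On the theory of prime producing sieves}, arXiv:2407.14368.

\bibitem{FouI} \'E.~Fouvry and H.~Iwaniec, \emph{Gaussian primes}, Acta Arith. \textbf{79} (1997), 249--287.

\bibitem{FI1} J.~Friedlander and H.~Iwaniec, \emph{The polynomial $X^2+Y^4$ captures its primes}, Ann. of Math. (2) \textbf{148} (1998), 945--1040.

\bibitem{FI3} J.~Friedlander and H.~Iwaniec, \emph{Opera de Cribro}, Amer. Math. Soc. Colloq. Publ. \textbf{57}, 2010.

\bibitem{Gra} A.~Granville, \emph{Consequences of ``No Siegel zeros''}, arXiv:2611.40179.

\bibitem{Har} G.~Harman, \emph{On the distribution of $\alpha p$ modulo one}, J. London Math. Soc. (2) \textbf{27} (1983), 9--18.

\bibitem{HB0} D.~R.~Heath-Brown, \emph{Prime numbers in short intervals and a generalized Vaughan identity}, Canad. J. Math. \textbf{34} (1982), 1365--1377.

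\bibitem{HB1} D.~R.~Heath-Brown, \emph{Primes represented by $x^3+2y^3$}, Acta Math. \textbf{186} (2001), 1--84.

\bibitem{HBL} D.~R.~Heath-Brown and X.~Li, \emph{Prime values of $a^2+p^4$}, Invent. Math. \textbf{208} (2017), 441--499.

\bibitem{HR} H.~A.~Helfgott and M.~Radziwi\l\l, \emph{Expansion, divisibility and parity}, arXiv:2103.06853.

\bibitem{Hux} M.~N.~Huxley, \emph{The large sieve inequality for algebraic number fields}, Mathematika \textbf{15} (1968), 178--187.

\bibitem{Kai} W.~Kai, \emph{Notes on Mitsui's Prime Number Theorem with Siegel zeros}, arXiv:2209.11816.

\bibitem{LSX} P.~C.-H.~Lam, D.~Schindler and S.~Y.~Xiao, \emph{On prime values of binary quadratic forms with a thin variable}, arXiv:1809.10755.

\bibitem{Mer1} J.~Merikoski, \emph{The polynomials $X^2+(Y^2+1)^2$ and $X^2+(Y^3+Z^3)^2$ also capture their primes}, arXiv:2112.03617.

\bibitem{Mer2} J.~Merikoski, \emph{On Gaussian primes in sparse sets}, arXiv:2302.11331.

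\bibitem{OAI} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint (2026), github.com/openai/math.

\bibitem{Sta} H.~M.~Stark, \emph{Some effective cases of the Brauer--Siegel theorem}, Invent. Math. \textbf{23} (1974), 135--152.

\bibitem{Tao} T.~Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016), e8.

\bibitem{Xiao} S.~Y.~Xiao, \emph{Prime values of $f(a,b^2)$ and $f(a,p^2)$, $f$ quadratic}, Algebra Number Theory \textbf{18} (2024), no.~9; arXiv:2111.04136.

\end{thebibliography}

\end{document}
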